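\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\uW}{\underline{W}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
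\DeclareMathOperator{\cofib}{cofib}

\title{Algebraic $K$-theory of modular group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite group $G$ and every finite field $k$ of characteristic $p$, we
determine the algebraic $K$-groups of $kG$ in terms of ordinary homology. The
$p$-primary part of $K_n(kG)$ is the $(n+1)$-st homology group, with Witt vector
coefficients, of an explicit space assembled from the centralizers in $G$ and the
$p$-th power map. The same formula gives the topological cyclic homology of $kG$
for any discrete group and any perfect field of characteristic $p$. As
applications, we show that the even $K$-groups in positive degrees vanish when the
Sylow $p$-subgroups of $G$ are cyclic or generalized quaternion, we find the orders
of the odd $K$-groups in this case, and we calculate all the $K$-groups of the
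quaternion group of order eight in characteristic two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we calculate the algebraic $K$-theory of the group algebra $kG$ of a
finite group over a finite field of characteristic $p$. The answer is the homology
of a space $E_G$ that can be written down directly from the group. We first recall
what is known about this problem.

Let $J$ be the radical of $kG$. For $n\ge 1$, the group $K_n(kG)$ is finite, and its
prime-to-$p$ part is $K_n(kG/J)$, which is given by Quillen's calculation for finite
fields \cite{Qu}. What has remained open since then is the $p$-primary part
$K_n(kG)_{(p)}$ when $p$ divides $|G|$. In degrees one and two, the main tools are
logarithms and symbols; see the work of Oliver \cite{Ol} and Magurn \cite{Ma}. In all
degrees, Hesselholt and Madsen \cite{HMa,HMb} settled the case of cyclic groups by
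means of topological cyclic homology. Hesselholt and Nikolaus \cite[\S1.4]{HN}
described $\TC(R[C_p])$ for a general connective ring $R$. L\"uck, Reich, Rognes and
Varisco \cite{LRRV} showed that the topological cyclic homology of a finite group
ring is a homotopy colimit over the cyclic subgroups. More recently, Vogeli
\cite{Vo} proved an induction theorem for a class of groups that he calls
$p$-isolated, and calculated their $K$-groups when the Sylow subgroups have order
$p$. We do not know of an earlier calculation in all degrees for any nonabelian
$p$-group.

The difficulty is not in describing $\THH(kG)$, which is the tensor product of
$\THH(k)$ with the free loop space of $BG$. It is that $\THH(k)$ has homotopy in
every nonnegative even degree, and the circle action and the Frobenius mix these
degrees with the homology of the centralizers in $G$. We show that $\THH(k)$ can be
removed from the answer altogether. The space that replaces it is the following.

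\begin{definition}\label{defEG}
Let $G$ be a finite group, and let $C(g)$ denote the centralizer of $g\in G$.
Consider the one-dimensional compact Lie groups
\[
\Lambda_g=(C(g)\times\RR)/\langle (g,-1)\rangle,\qquad
\Lambda'_g=(C(g)\times\RR)/\langle (g^p,-p)\rangle
\]
and the homomorphisms
\[
\Lambda_g\xleftarrow{\ \alpha\ }\Lambda'_g\xrightarrow{\ \psi\ }\Lambda_{g^p},
\qquad \alpha(c,r)=(c,r),\quad \psi(c,r)=(c,r/p).
\]
Let $g$ run over representatives of the conjugacy classes, and identify the groups
attached to conjugate elements by conjugation. The space $E_G$ is obtained from
$\coprod_g B\Lambda_g$ by attaching, for each $g$, a cylinder
$B\Lambda'_g\times[0,1]$ along $B\alpha$ and $B\psi$. For a perfect field $k$ of
characteristic $p$, we let $\uW$ be the local system on $E_G$ which is constant with
value $W(k)$ on each of these pieces, and which is glued by the identity along
$\alpha$ and by the Witt vector Frobenius along $\psi$.
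\end{definition}

\begin{theorem}\label{thmA}
Let $G$ be a finite group and $k$ a finite field of characteristic $p$. Then for all
$n\ge1$, we have
\[
K_n(kG)\simeq K_n(kG/J)\oplus H_{n+1}(E_G;\uW).
\]
In particular, $K_n(\FF_pG)_{(p)}\simeq H_{n+1}(E_G;\ZZ_p)$.
(\textit{cf.}~Proposition~\ref{finite}.)
\end{theorem}

The space $E_G$ has the homotopy type of a CW complex with finitely many cells in
each dimension. Theorem~\ref{thmA} is a special case of a statement about free loop
spaces, in which the group need not be finite. The monoid of maps
$z\mapsto az^{p^n}$ of the circle acts on $LBG$ by precomposition, and $E_G$ is a
model for the homotopy orbits. We write $\cE_k(LBG)$ for the corresponding chain
complex with coefficients in $\uW$ (Construction~\ref{consE}).

\begin{theorem}[Comparison theorem]\label{thmB}
Let $G$ be any discrete group and $k$ a perfect field of characteristic $p$. Then
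there is a natural equivalence
\[
\TC(kG)\simeq\Sigma^{-1}\cE_k(LBG)^\wedge_p .
\]
(\textit{cf.}~Proposition~\ref{comparison}.)
\end{theorem}

One can view Theorem~\ref{thmB} as a counterpart over $k$ of the formula of
B\"okstedt, Hsiang and Madsen \cite{BHM} for spherical group rings. The two
situations are also related by the fibre square of Antieau, Mathew, Morrow and
Nikolaus \cite[\S2]{AMMN}. Our proof is independent of these two results. We regard
both sides as functors on spaces with an action of the above monoid. By a theorem of
Clausen, Mathew and Morrow \cite{CMM}, the left-hand side preserves colimits, so it
is enough to treat the free object. This object is a summand of $\THH(k[t])$, and
its topological cyclic homology is concentrated in a single degree, so that no
higher coherences need to be checked. The idea of encoding the power maps of a loop
space in such an action goes back to Goodwillie's epicyclic spaces (see \cite{BFG}).
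McCandless \cite{Mc} used it, together with the same free object, to study $\TR$.

The first consequence concerns the assembly map. Ullmann and Wu \cite{UW} showed
that the Loday assembly map of a finite group with coefficients in a finite field
need not be injective. At the characteristic of the field, there is no such
phenomenon.

\begin{corollary}\label{corC}
For every discrete group $G$ and every perfect field $k$ of characteristic $p$, the
assembly map $K(k)\otimes BG_+\to K(kG)$ has a retraction after $p$-completion.
(\textit{cf.}~Proposition~\ref{assembly}.)
\end{corollary}

In particular, for finite $G$ the group $H_n(G;\ZZ_p)$ is a direct summand of
$K_n(kG)$ for $n\ge1$. A formula valid for all groups therefore cannot be more
explicit than group homology. In Proposition~\ref{Ktwo}, we spell out what
Theorem~\ref{thmA} says about $K_2$ of a $p$-group. When the cohomology of the
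centralizers is known, one obtains closed formulas. We carry this out for all groups
whose mod $p$ cohomology is periodic.

\begin{theorem}\label{thmD}
Let $G$ be a finite group whose Sylow $p$-subgroups are cyclic or generalized
quaternion. Let $N$ be the number of conjugacy classes of elements of order
divisible by $p$, and let $q$ be a power of $p$. Then for all $m\ge1$,
\[
K_{2m}(\FF_qG)=0\qquad\text{and}\qquad |K_{2m-1}(\FF_qG)_{(p)}|=q^{mN}.
\]
(\textit{cf.}~Proposition~\ref{periodic}.)
\end{theorem}

For cyclic $p$-groups, this is due to Hesselholt and Madsen. The theorem also
applies, for example, to $\mathrm{SL}_2(\FF_r)$ with $r$ odd and $p=2$. For the
quaternion group $Q_8$, we determine the groups themselves.

\begin{theorem}\label{thmE}
Let $k=\FF_{2^f}$ and $n\ge1$. Then $K_n(kQ_8)\simeq K_n(k)\oplus L_n^{\oplus f}$,
where
\[
L_n=
\begin{cases}
(\ZZ/8)^{s}\oplus\ZZ/4\oplus(\ZZ/2)^{5s+2} & \text{if } n=4s+1,\\
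(\ZZ/8)^{s}\oplus(\ZZ/2)^{5s} & \text{if } n=4s-1,\\
0 & \text{if $n$ is even.}
\end{cases}
\]
(\textit{cf.}~Section~\ref{secQ}.)
\end{theorem}

\subsection*{Further remarks}
The equivalence of Theorem~\ref{thmB} is natural for group homomorphisms, but we do
not study its compatibility with products or transfers. We also do not know whether
the length of $K_n(kG)_{(p)}$ is eventually a quasi-polynomial in $n$ for every
finite group, as it is in Theorem~\ref{thmD}.

\subsection*{Outline of the paper}
Section~\ref{secrecall} lists the results on cyclotomic spectra that we use. We
define the two functors to be compared in Section~\ref{seclifts}, and evaluate them
on the free object in Section~\ref{secfree}. Theorem~\ref{thmB} and
Corollary~\ref{corC} are proved in Section~\ref{seccomp}, and Theorem~\ref{thmA} in
Section~\ref{secfinite}. Section~\ref{secp} gives a smaller model for $p$-groups.
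Theorems~\ref{thmD} and~\ref{thmE} are the subject of Sections~\ref{secper}
and~\ref{secQ}.

\subsection*{Notations and conventions}
Throughout, $k$ is a perfect field of characteristic $p$, we write $W=W(k)$, and
$\sigma$ is the Frobenius of $W$. The circle group is $\TT$, and
$\rho\colon\TT\to\TT$ is the map $z\mapsto z^p$. For a $\TT$-space $X$, we write
$\rho^*X$ for the same space with $\TT$ acting through $\rho$. We work with
$\infty$-categories, and chain complexes are regarded as spectra. The functors $\TC$
and $\TR$ are the $p$-typical ones and are $p$-completed. We put
$K_n(A;\ZZ_p)=\pi_n(K(A)^\wedge_p)$. The Pontryagin dual of a finite abelian group
$M$ is $M^\vee$.

\section{Some results on cyclotomic spectra}

This section introduces two functors on spaces with a Frobenius lift. Its main
results are Lemmas~\ref{freeE} and~\ref{freeTC}, which show that they have the same
value on the free object.

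\subsection{Recollections}\label{secrecall}
We use cyclotomic spectra in the sense of Nikolaus and Scholze \cite{NS}. Their
colimits are formed on underlying spectra. For bounded below cyclotomic spectra,
there is a natural fibre sequence $\TC\to\TR\xrightarrow{1-F}\TR$. We will need the
following four results.

\begin{theorem}[{\cite[\S\S IV.2, IV.3]{NS}}]\label{NS}
For a discrete monoid $\Gamma$, there is a natural equivalence of cyclotomic spectra
$\THH(k\Gamma)\simeq\THH(k)\otimes\Sigma^\infty_+B^{\mathrm{cyc}}\Gamma$. The
Frobenius at $p$ of the second factor is induced by a natural $\TT$-map
$\rho^*B^{\mathrm{cyc}}\Gamma\to B^{\mathrm{cyc}}\Gamma$. If $\Gamma$ is a group,
then $B^{\mathrm{cyc}}\Gamma\simeq LB\Gamma$, and this map is precomposition with
$\rho$. The map $B^{\mathrm{cyc}}\NN\to B^{\mathrm{cyc}}\ZZ\simeq L\TT$ is an
equivalence on the components of positive degree.
\end{theorem}

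\begin{theorem}[{\cite[Thm.~2.7]{CMM}}]\label{CMM}
The functor $\TC/p$ from connective cyclotomic spectra to spectra preserves all
colimits.
\end{theorem}

\begin{theorem}[{\cite{He}, \cite{GH}; see also \cite[\S2]{CMM}}]\label{dRW}
Let $A$ be a smooth $k$-algebra. Then $\pi_*\TR(A)\simeq W\Omega^*_A$, compatibly
with $F$, and $\pi_0\TR(A)\to\pi_0\THH(A)$ is the projection $W(A)\to A$. Let
$\nu^n(A)$ and $\tilde\nu^n(A)$ be the kernel and cokernel of
$1-C^{-1}\colon\Omega^n_A\to\Omega^n_A/d\Omega^{n-1}_A$. Then there are natural exact
sequences
\[
0\to\tilde\nu^{n+1}(A)\to\pi_n(\TC(A)/p)\to\nu^n(A)\to0 .
\]
\end{theorem}

\begin{theorem}[{\cite[Thm.~C]{HMa}}]\label{HM}
For a finite-dimensional $k$-algebra $A$, the cyclotomic trace
$K_n(A;\ZZ_p)\to\pi_n\TC(A)$ is an isomorphism for all $n\ge0$.
\end{theorem}

\subsection{Spaces with a Frobenius lift}\label{seclifts}

\begin{definition}
Let $\cM_n$ be the space of maps $\TT\to\TT$ of the form $z\mapsto az^{p^n}$ with
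$a\in\TT$. Then $\cM=\coprod_{n\ge0}\cM_n$ is a topological monoid under
composition, with $\cM_0=\TT$ and $\pi_0\cM=\NN$. An \emph{$\cM$-space} is a space
with a right action of $\cM$, i.e., a presheaf on the one-object $\infty$-category
$B\cM$.
\end{definition}

An $\cM$-space $X$ is in particular a $\TT$-space. Since $\rho\circ a=a^p\circ\rho$
for $a\in\TT$, the action of $\rho$ is a $\TT$-map
\[
\psi\colon\rho^*X\to X .
\]

\begin{example}\label{exfree}
Any free loop space is an $\cM$-space by precomposition. The representable presheaf
is $\cM$ itself, and its endomorphisms are given by postcomposition. The inclusion
$\cM\to L\TT$ is an equivalence onto the components whose degree is a power of $p$.
\end{example}

\begin{construction}\label{consT}
Let $X$ be an $\cM$-space. The map $\psi$ is adjoint to a map $X\to X^{hC_p}$, which
gives a Frobenius
\[
\Sigma^\infty_+X\to(\Sigma^\infty_+X)^{hC_p}\to(\Sigma^\infty_+X)^{tC_p}.
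\]
Tensoring with $\THH(k)$, we obtain a connective cyclotomic spectrum
$\THH(k)\otimes X_+$. No data are required at primes other than $p$, since the
corresponding Tate constructions vanish. We set
\[
\mathcal{T}_k(X)=\TC(\THH(k)\otimes X_+).
\]
By Theorem~\ref{NS}, we have $\mathcal{T}_k(LBG)\simeq\TC(kG)$ for every discrete
group $G$.
\end{construction}

\begin{construction}\label{consE}
Let $X$ be an $\cM$-space. There are two natural maps
\[
\alpha,\psi\colon(\rho^*X)_{h\TT}\to X_{h\TT}.
\]
The first is induced by the identity of $X$ and the homomorphism $\rho$, and the
second by the $\TT$-map $\psi$. We set
\[
\cE_k(X)=\cofib\Bigl(\alpha_*\otimes1-\psi_*\otimes\sigma\colon
C_*((\rho^*X)_{h\TT})\otimes W\to C_*(X_{h\TT})\otimes W\Bigr).
\]
This is the chain complex of the homotopy coequalizer of $\alpha$ and $\psi$, with
coefficients in the local system that is glued from $W$ by the identity along
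$\alpha$ and by $\sigma$ along $\psi$.
\end{construction}

\subsection{The free object}\label{secfree}
We write $\lambda\colon\cM\to\cM$ for postcomposition with $\rho$. It is an
endomorphism of the $\cM$-space $\cM$, and its class generates $\pi_0\cM$.

\begin{lemma}\label{freeE}
The complex $\cE_k(\cM)$ has homology only in degree $0$. There is an isomorphism
$W\simeq H_0(\cE_k(\cM))$ under which $\lambda$ acts as $\sigma^{-1}$.
\end{lemma}

\begin{proof}
Put $A_n=C_*((\rho^*\cM_n)_{h\TT})\otimes W$ and $B_n=C_*((\cM_n)_{h\TT})\otimes W$.
Then $\alpha_*\otimes1$ maps $A_n$ to $B_n$. Since
$\psi\colon\rho^*\cM_n\to\cM_{n+1}$ is a homeomorphism, $\psi_*\otimes\sigma$ is an
equivalence from $A_n$ to $B_{n+1}$. The complex $\cE_k(\cM)$ is the colimit over
$r\ge 0$ of the cofibres of $\bigoplus_{n<r}A_n\to\bigoplus_{n\le r}B_n$, and all
transition maps are therefore equivalences. Hence $\cE_k(\cM)\simeq B_0$, and
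$B_0\simeq W$ because $\TT$ acts simply transitively on $\cM_0$.

For $a\in W$, let $a_n\in H_0(\cE_k(\cM))$ be the class of $a$ placed in $B_n$. The
defining relation is $a_n=(\sigma a)_{n+1}$. Thus
$\lambda(a_0)=a_1=(\sigma^{-1}a)_0$.
\end{proof}

\begin{lemma}\label{freeTC}
The spectrum $\mathcal{T}_k(\cM)$ has homotopy only in degree $-1$. There is an
isomorphism $W\simeq\pi_{-1}\mathcal{T}_k(\cM)$ under which $\lambda$ acts as
$\sigma^{-1}$.
\end{lemma}

\begin{proof}
Let $A=k[t]$. The Frobenius lift on $B^{\mathrm{cyc}}\NN$ multiplies degrees by $p$.
So the cyclotomic spectrum $\THH(A)$ is the direct sum of three parts: the part of
degree zero, which is $\THH(k)$; the part whose degrees are powers of $p$; and the
rest. By Theorem~\ref{NS} and Example~\ref{exfree}, the second part is
$\THH(k)\otimes\cM_+$. Let $\epsilon$ be the idempotent projecting onto it. The
$k$-algebra endomorphism $t\mapsto t^p$ of $A$ preserves the decomposition, and it
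induces $\lambda$ on the second part.

The Cartier operator is locally nilpotent on $\Omega^1_A=k[t]\,dt$. Hence $C-1$ is
bijective on $\Omega^1_A$, which means that $\nu^1(A)=\tilde\nu^1(A)=0$. Moreover,
$\nu^0(A)=\FF_p=\nu^0(k)$ and $\Omega^n_A=0$ for $n\ge2$. By Theorem~\ref{dRW}, the
map $\TC(k)/p\to\TC(A)/p$ is an isomorphism on $\pi_n$ for $n\neq-1$. It follows
that $\mathcal{T}_k(\cM)/p$ has homotopy only in degree $-1$. As
$\mathcal{T}_k(\cM)$ is $p$-complete, it too has homotopy only in degree $-1$, and
$D=\pi_{-1}\mathcal{T}_k(\cM)$ is derived $p$-complete and $p$-torsion free.

By Theorem~\ref{dRW}, we have $\pi_{-1}\TC(A)=W(A)/(1-F)W(A)$, and $D$ is the image
of $\epsilon$ on this group. Consider the additive map
\[
\iota\colon W\to D,\qquad a\mapsto\epsilon(a[t]).
\]
We have $a[t^p]=F(\sigma^{-1}(a)[t])\equiv\sigma^{-1}(a)[t]$ modulo the image of
$1-F$. Therefore $\lambda\iota=\iota\sigma^{-1}$.

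It remains to see that $\iota$ is bijective modulo $p$. For $x\in W(A)$, we have
$Vx\equiv FVx=px$ modulo the image of $1-F$. So the projection $W(A)\to A$ induces
an isomorphism
\[
\pi_{-1}\TC(A)\otimes\FF_p\simeq A/\{b-b^p: b\in A\}.
\]
The projection $\pi_0\TR(A)\to\pi_0\THH(A)$ commutes with $\epsilon$, and
$\epsilon A=\bigoplus_{n\ge0}k\,t^{p^n}$. Consequently, $D/p$ is the quotient of
$\bigoplus_n k\,t^{p^n}$ by the relations $at^{p^n}=a^pt^{p^{n+1}}$. Since $k$ is
perfect, $a\mapsto at$ is an isomorphism from $k$ onto this quotient. This map is
the reduction of $\iota$, which finishes the proof.
\end{proof}

\section{\texorpdfstring{$K$}{K}-groups via ordinary homology}

We now prove the comparison theorem, and then make it explicit, first for finite
groups and then for $p$-groups.

\subsection{The comparison theorem}\label{seccomp}

\begin{proposition}\label{comparison}
There is an equivalence $\mathcal{T}_k(X)\simeq\Sigma^{-1}\cE_k(X)^\wedge_p$ which
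is natural in the $\cM$-space $X$. In particular,
$\TC(kG)\simeq\Sigma^{-1}\cE_k(LBG)^\wedge_p$ for every discrete group $G$.
\end{proposition}

\begin{proof}
We view $\Sigma\mathcal{T}_k$ and $\cE_k(\cdot)^\wedge_p$ as functors from
$\cM$-spaces to $p$-complete spectra. The second one preserves colimits by
construction. The functor $X\mapsto\THH(k)\otimes X_+$ to connective cyclotomic
spectra preserves colimits, and a map of $p$-complete spectra is an equivalence if
it is one modulo $p$. So the first functor preserves colimits by Theorem~\ref{CMM}.

By the universal property of presheaves \cite[Thm.~5.1.5.6]{Lu}, it suffices to give
an equivalence between the restrictions of the two functors along the Yoneda
embedding of $B\cM$. By Lemmas~\ref{freeE} and~\ref{freeTC}, both restrictions take
values in spectra with homotopy only in degree $0$. These form the ordinary category
of abelian groups. A functor from $B\cM$ to an ordinary category is the same as an
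object with an action of $\pi_0\cM=\NN$. By the same two lemmas, this object is
$(W,\sigma^{-1})$ in both cases.
\end{proof}

\begin{example}\label{expoint}
Let $X$ be a point. On $H_{2i}(B\TT;W)=W$, the map
$\alpha_*\otimes1-\psi_*\otimes\sigma$ is $p^i-\sigma$, which is bijective for
$i>0$. We recover the fact that $\TC(k)$ is the fibre of $1-\sigma\colon W\to W$.
\end{example}

\begin{proposition}\label{assembly}
For every discrete group $G$, the map $(K(k)\otimes BG_+)^\wedge_p\to K(kG)^\wedge_p$
has a retraction.
\end{proposition}

\begin{proof}
Since $k$ is perfect, $K(k)^\wedge_p\simeq\ZZ_p$ (Theorem~\ref{HM} and
Example~\ref{expoint}). Proposition~\ref{comparison} provides a natural map
\[
\partial_X\colon\mathcal{T}_k(X)\to\bigl(C_*((\rho^*X)_{h\TT})\otimes W\bigr)^\wedge_p .
\]
The constant loops form a component $BG$ of $LBG$ on which $\cM$ acts trivially. Let
$r$ be the composite of $\partial_{LBG}$, the projection onto the summand given by
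the component $BG\times B\TT$, and the map induced by $BG\times B\TT\to BG$. The
assembly map for $\TC$ is the map $\mathcal{T}_k(BG)\to\mathcal{T}_k(LBG)$, and the
cyclotomic trace commutes with assembly. By naturality of $\partial$, the composite
\[
(\ZZ_p\otimes BG_+)^\wedge_p\to K(kG)^\wedge_p\to\TC(kG)\xrightarrow{\ r\ }
(W\otimes BG_+)^\wedge_p
\]
is obtained from the corresponding map $\ZZ_p\to W$ for the trivial group by
tensoring with $BG_+$. By Example~\ref{expoint}, that map is an isomorphism onto
$W^{\sigma=1}=\ZZ_p$. This subgroup is a direct summand of $W$, because the quotient
is $p$-complete and torsion free, hence the $p$-completion of a free module.
\end{proof}

\subsection{Finite groups}\label{secfinite}
From now on, $G$ is finite. We write $\Lambda_g(G)$ for $\Lambda_g$ when the ambient
group has to be specified.

\begin{lemma}\label{loops}
For $X=LBG$, there are equivalences $X_{h\TT}\simeq\coprod_gB\Lambda_g$ and
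$(\rho^*X)_{h\TT}\simeq\coprod_gB\Lambda'_g$, where $g$ runs over the conjugacy
classes. Under these equivalences, the maps $\alpha$ and $\psi$ of
Construction~\ref{consE} are induced by those of Definition~\ref{defEG}.
\end{lemma}

\begin{proof}
The space $X_{h\TT}$ is the classifying space of the topological groupoid of pairs
$(S,P)$, where $S$ is a $\TT$-torsor and $P$ is a principal $G$-bundle on $S$. Up to
isomorphism, $S=\RR/\ZZ$ and $P$ is the quotient of $G\times\RR$ by
$(x,y+1)\sim(gx,y)$, for an element $g$ that is unique up to conjugacy. Every
automorphism of this pair has the form $(x,y)\mapsto(cx,y+r)$ with $c\in C(g)$ and
$r\in\RR$. It is the identity exactly when $(c,r)$ is a power of $(g,-1)$. So the
automorphism group is $\Lambda_g$.

Similarly, $(\rho^*X)_{h\TT}$ classifies pairs $(S',P)$ in which $P$ is a principal
$G$-bundle on $S'/C_p$. Taking $S'=\RR/p\ZZ$ and $P$ as above, we find the
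automorphism group $\Lambda'_g$. The map $\alpha$ sends $(S',P)$ to $(S'/C_p,P)$.
The map $\psi$ pulls $P$ back to $S'$, where its monodromy is $g^p$. Rescaling
$\RR/p\ZZ$ to $\RR/\ZZ$ gives the stated formulas.
\end{proof}

\begin{proposition}\label{finite}
For all $n\ge0$, we have $K_n(kG;\ZZ_p)\simeq H_{n+1}(E_G;\uW)$. If $k$ is finite
and $n\ge1$, then $K_n(kG)\simeq K_n(kG/J)\oplus H_{n+1}(E_G;\uW)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{loops}, $\cE_k(LBG)$ is the chain complex of $E_G$ with coefficients
in $\uW$. It is already $p$-complete, since the classifying spaces of compact Lie
groups have finitely generated homology groups. The first assertion now follows from
Proposition~\ref{comparison} and Theorem~\ref{HM}.

Let $k$ be finite and $n\ge1$. Then $K_n(kG)$ is finite \cite[IV.1.16]{We} and
$K_0(kG)$ is free, so $K_n(kG;\ZZ_p)=K_n(kG)_{(p)}$. Since $J$ is a nilpotent ideal
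in an $\FF_p$-algebra, $K_n(kG)\to K_n(kG/J)$ is an isomorphism after inverting $p$
\cite[Ch.~IV, \S1]{We}. The target has order prime to $p$ by \cite{Qu}.
\end{proof}

For calculations, it is convenient to use cohomology. Let
\[
d^j\colon\bigoplus_gH^j(B\Lambda_g;W)\to\bigoplus_gH^j(B\Lambda'_g;W),\qquad
(x_g)_g\mapsto(\alpha^*x_g-\sigma^{-1}\psi^*x_{g^p})_g .
\]

\begin{corollary}\label{dual}
Let $k$ be finite. Then $d^2$ is injective, and for $n\ge1$ there is an exact
sequence
\[
0\to\Coker(d^{n+1})\to(K_n(kG)_{(p)})^\vee\to\Ker(d^{n+2})\to0 .
\]
\end{corollary}

\begin{proof}
The trace form identifies $W$ with its $\ZZ_p$-linear dual, and the adjoint of
$\sigma$ is $\sigma^{-1}$. So the $j$-th cohomology group $H^j$ of the
$\ZZ_p$-linear dual of $\cE_k(LBG)$ is an extension of $\Ker(d^j)$ by
$\Coker(d^{j-1})$. By Proposition~\ref{finite}, the homology of $\cE_k(LBG)$ is free
in degree $1$ and finite in degrees $\ge2$. The universal coefficient theorem gives
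$H^2=0$ and $H^{n+2}\simeq(K_n(kG)_{(p)})^\vee$ for $n\ge1$.
\end{proof}

\subsection{Finite \texorpdfstring{$p$}{p}-groups}\label{secp}
For a $p$-group, the graph underlying $E_G$ is a tree with root $1$, together with a
loop at the root. This allows us to remove both the loop and the local system. In
this subsection, homology has coefficients in $\ZZ_p$.

\begin{construction}
Let $G$ be a finite $p$-group. The space $E_G^\circ$ is obtained from $E_G$ by
omitting the cylinder for $g=1$ and collapsing $B\Lambda_1=BG\times B\TT$ onto $BG$.
It contains $BG$ as a subspace.
\end{construction}

\begin{proposition}\label{pgroup}
Let $G$ be a finite $p$-group and $k=\FF_{p^f}$. For $n\ge1$,
\[
K_n(kG)_{(p)}\simeq H_n(G)\oplus H_{n+1}(E_G^\circ)\oplus
H_{n+1}(E_G^\circ,BG)^{\oplus(f-1)} .
\]
\end{proposition}

\begin{proof}
The map defining $\cE_k(LBG)$ sends the summand for $g=1$ to the summand for $g=1$.
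There it is the endomorphism $(1\times B\rho)_*\otimes1-1\otimes\sigma$ of
$C_*(BG\times B\TT)\otimes W$. Since $B\rho$ is zero on the reduced mod $p$ homology
of $B\TT$, this endomorphism is an equivalence on the fibre of the projection to
$C_*(BG)\otimes W$. We may thus replace both summands by $C_*(BG)\otimes W$, and the
endomorphism by $1\otimes(1-\sigma)$.

Next, for $g$ of order $p^h$, we change coordinates by $\sigma^h$ on both summands
indexed by $g$. If $g\ne1$, then $g^p$ has order $p^{h-1}$, so $\psi_*\otimes\sigma$
becomes $\psi_*\otimes1$. Denoting the inclusion of $BG$ by $i$, we obtain
\[
\cE_k(LBG)\simeq\cofib\bigl(i_*\otimes(1-\sigma)\colon C_*(BG)\otimes W\to
C_*(E_G^\circ)\otimes W\bigr).
\]
By the normal basis theorem, $\sigma$ cyclically permutes a $\ZZ_p$-basis of $W$.
Hence $1-\sigma$ has the matrix $\mathrm{diag}(0,1,\dots,1)$ in suitable bases of
its source and target. The cofibre is therefore the direct sum of $\Sigma C_*(BG)$,
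$C_*(E_G^\circ)$ and $f-1$ copies of $C_*(E_G^\circ,BG)$, with coefficients in
$\ZZ_p$. We conclude by Proposition~\ref{finite}.
\end{proof}

The following is an analogue in characteristic $p$ of the exact sequence that Oliver
proposed for $K_2$ of $p$-adic group rings \cite[Ch.~9]{Ol}. Let $S(G)$ be the
$\ZZ_p$-module generated by symbols $[g,h]$, one for each conjugacy class of pairs
of commuting elements, subject to the relations
\[
[g,hh']=[g,h]+[g,h'],\qquad[g,g]=[1,h]=0,\qquad[g^p,h]=p[g,h]
\]
for $g\in G$ and $h,h'\in C(g)$.

\begin{proposition}\label{Ktwo}
Let $G$ be a finite $p$-group. Then
$K_2(\FF_{p^f}G)\simeq K_2(\FF_pG)\oplus S(G)^{\oplus(f-1)}$, and there is an exact
sequence
\[
H_3(G)\to K_2(\FF_pG)/H_2(G)\to S(G)\to H_2(G).
\]
\end{proposition}

\begin{proof}
In view of Proposition~\ref{pgroup} and the homology sequence of the pair
$(E_G^\circ,BG)$, it suffices to show that $H_3(E_G^\circ,BG)\simeq S(G)$.

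The characters $\Lambda_g\to\RR/\ZZ$ and $\Lambda'_g\to\RR/p\ZZ$ both have kernel
$C(g)$. They define line bundles $L$ and $L'$ whose circle bundles are $BC(g)$, and
we have $\psi^*L=L'$ and $\alpha^*L=(L')^{\otimes p}$. So $\alpha$ and $\psi$ lift to
maps of the pairs of disc and circle bundles, of fibre degree $p$ and $1$,
respectively. On circle bundles, $\alpha$ is the identity of $BC(g)$, and $\psi$ is
induced by $C(g)\subseteq C(g^p)$. Their difference is an equivalence on
$\bigoplus_{g\neq1}C_*(BC(g))$, since $\psi$ acts nilpotently there. By the Thom
isomorphism, $C_*(E_G^\circ,BG)$ is thus the cofibre of a map
\[
\bigoplus_{g\ne1}\Sigma^2C_*(B\Lambda'_g)\to\bigoplus_{g\ne1}\Sigma^2C_*(B\Lambda_g)
\]
which induces $p\alpha_*-\psi_*$ on homology. On $H_0$ of the classifying spaces,
this map is triangular with diagonal entries $p$, hence injective. So
$H_3(E_G^\circ,BG)$ is its cokernel on $H_1$. As
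$H_1(B\Lambda_g)=C(g)^{\mathrm{ab}}/\langle g\rangle$ and
$H_1(B\Lambda'_g)=C(g)^{\mathrm{ab}}/\langle g^p\rangle$, this cokernel is $S(G)$.
\end{proof}

\section{Groups with periodic cohomology}

In this section, $k=\FF_q$ is a finite field, and the Sylow $p$-subgroups of $G$ are
cyclic or generalized quaternion. The same is then true for every subgroup $C$ of
$G$, so that $H^j(C;\ZZ_p)=0$ for odd $j$ \cite[Ch.~XII]{CE}.

\subsection{Vanishing of the even \texorpdfstring{$K$}{K}-groups}\label{secper}
For a map $u$ of abelian groups with finite kernel and cokernel, we set
$h(u)=|\Coker u|/|\Ker u|$. This number is multiplicative in compositions and in
short exact sequences.

\begin{lemma}\label{herbrand}
The spaces $B\Lambda_g$ and $B\Lambda'_g$ have no $\ZZ_p$-cohomology in odd degrees.
For $m\ge1$, the map $d^{2m}$ has finite kernel and cokernel, and
$h(d^{2m})=q^{mN}$, with $N$ as in Theorem~\ref{thmD}.
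\end{lemma}

\begin{proof}
Let $t$ and $t'$ be the first Chern classes of the characters $\Lambda_g\to\RR/\ZZ$
and $\Lambda'_g\to\RR/p\ZZ$. Then $\alpha^*t=pt'$ and $\psi^*t=t'$. The Gysin
sequence of the circle bundle $BC(g)\to B\Lambda_g$ shows that multiplication by $t$
is surjective in odd degrees. By induction, the odd cohomology vanishes, and we get
exact sequences
\begin{equation}\label{gysin}
0\to H^{2m-2}(B\Lambda_g;W)\xrightarrow{\ t\ }H^{2m}(B\Lambda_g;W)\to
H^{2m}(C(g);W)\to0 .
\end{equation}
The same holds for $\Lambda'_g$ and $t'$. In particular, $H^{2m}(B\Lambda_g;W)$ is
finitely generated of rank one over $W$, and $t^m$ spans it rationally.

The map $\alpha^*$ takes \eqref{gysin} to the sequence for $\Lambda'_g$. It is the
identity on the right-hand term and $p\alpha^*$ on the left-hand term.
Multiplication by $p$ on a finitely generated $W$-module of rank one has $h=q$. By
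induction, $h(\alpha^*)=q^m$ in degree $2m$.

Now filter the source and target of $d^{2m}$ by the $p$-part of the order of $g$.
The map is then block triangular. It has a diagonal block $\alpha^*$ for each of the
$N$ classes of order divisible by $p$, and one further block for all the classes of
order prime to $p$. These last classes are permuted by $g\mapsto g^p$, and $\psi$ is
an isomorphism for each of them. Up to an isomorphism, the last block is therefore
the endomorphism $1-u$ with $u=(\sigma^{-1}\psi^*)^{-1}\alpha^*$. Rationally, $u$ is
$p^m$ times an automorphism of finite order. So $\det(1-u)$ is a $p$-adic unit, and
$h(1-u)=1$.
\end{proof}

Let $P\subset\mathrm{SU}(2)$ be a generalized quaternion group. The map
$(c,r)\mapsto e^{\pi ir}c$ identifies $\Lambda=\Lambda_{-1}(P)$ with the subgroup
$P\cdot\TT$ of $\mathrm{U}(2)$, where $\TT$ denotes the scalar matrices. This group
acts on the Riemann sphere $\PP^1$ through the dihedral group $P/\{\pm1\}$, which
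has three orbits that are not free. Their stabilizers in $\Lambda$ are
$A_i=Z_i\cdot\TT=\Lambda_{-1}(Z_i)$ for $i=1,2,3$, where the $Z_i\subset P$ are
cyclic subgroups containing $-1$.

\begin{lemma}\label{detect}
The restriction map $H^*(B\Lambda;\ZZ_2)\to\prod_{i=1}^3H^*(BA_i;\ZZ_2)$ is
injective.
\end{lemma}

\begin{proof}
The map is rationally injective, since $t^m$ is nonzero on the scalar matrices. So
its kernel consists of torsion classes of even degree. By the projective bundle
theorem, $H^*(B\Lambda)$ injects into the equivariant cohomology
$H^*_\Lambda(\PP^1)$. Let $Y\subset\PP^1$ be the union of the three special orbits,
so that $H^*_\Lambda(Y)=\prod_iH^*(BA_i)$. This vanishes in odd degrees. Hence the
kernel of $H^{2m}_\Lambda(\PP^1)\to H^{2m}_\Lambda(Y)$ is $H^{2m}_\Lambda(\PP^1,Y)$,
and it suffices to show that this group is torsion free.

All points outside $Y$ have the central subgroup $\TT$ as their stabilizer. The
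orbit space of the pair is a $2$-sphere with three marked points, whose relative
cohomology is $\ZZ_2^2$ in degree $1$ and $\ZZ_2$ in degree $2$. The spectral
sequence of the projection to the orbit space has two adjacent columns, and it gives
$H^{2m}_\Lambda(\PP^1,Y)\simeq H^{2m-2}(B\TT)$. This is torsion free.
\end{proof}

\begin{proposition}\label{periodic}
For all $m\ge1$, the map $d^{2m}$ is injective. Consequently, $K_{2m}(kG)=0$ and
$|K_{2m-1}(kG)_{(p)}|=q^{mN}$.
\end{proposition}

\begin{proof}
By Corollary~\ref{dual} and Lemma~\ref{herbrand}, we have
\[
(K_{2m-1}(kG)_{(p)})^\vee\simeq\Coker(d^{2m}),\qquad
(K_{2m}(kG)_{(p)})^\vee\simeq\Ker(d^{2m+2}).
\]
Since $K_{2m}(kG/J)=0$, the second assertion follows from the first and
Lemma~\ref{herbrand}. We know that $d^2$ is injective. So let $m\ge2$ and
$(x_g)\in\Ker(d^{2m})$. The kernel is finite, so each $x_g$ is torsion. For any
subgroup $H\subseteq G$, the map $LBH\to LBG$ is a map of $\cM$-spaces. Thus the
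restrictions of the $x_g$ to the groups $\Lambda_g(H)$, for $g\in H$, form an
element of the corresponding kernel for $H$.

Suppose first that $G$ is a $p$-group. Let $Z$ be a cyclic subgroup containing $g$,
and choose a generator $y$ of $Z$ with $g=y^{p^j}$. The group $\Lambda_y(Z)$ is a
circle, so the torsion class $x_y$ restricts to zero on it. For the abelian group
$Z$, all the maps $\psi$ are isomorphisms. The relations
$\psi^*x_{z^p}=\sigma\alpha^*x_z$ for $z=y,y^p,\dots$ then show that $x_g$ restricts
to zero on $\Lambda_g(Z)$. In particular, $x_g=0$ whenever $C(g)$ is cyclic. The
only other case is that $G$ is generalized quaternion and $g=\pm1$. Here $x_{-1}=0$
by Lemma~\ref{detect}. Then $x_1=0$ as well, because
$\psi\colon\Lambda'_{-1}\to\Lambda_1$ is an isomorphism. This proves the proposition
for $p$-groups, over every finite field of characteristic $p$.

In general, fix $g\in G$. Let $s$ be its prime-to-$p$ part, and let $P$ be a Sylow
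$p$-subgroup of $C(g)$. Then $H=\langle s\rangle\times P$ contains $g$ as a central
element. The algebra $kH$ is a product of group algebras of $P$ over finite
extensions of $k$. By the case already treated, $K_{2m-2}(kH)=0$, so $d^{2m}$ is
injective for $H$. Hence $x_g$ restricts to zero on $\Lambda_g(H)$. This subgroup
has index $[C(g):H]$ in $\Lambda_g(G)$, which is prime to $p$. By transfer, $x_g=0$.
\end{proof}

\subsection{The quaternion group of order eight}\label{secQ}
Let $Q=Q_8$ and $p=2$. All homology and cohomology in this subsection has
coefficients in $\ZZ_2$. Let $e\in H^4(Q)$ be the second Chern class of
$Q\subset\mathrm{SU}(2)$. Recall that $H^{4j}(Q)\simeq\ZZ/8$ is generated by $e^j$
for $j\ge1$, and that $H^{4j+2}(Q)=e^jH^2(Q)\simeq(\ZZ/2)^2$ for $j\ge0$.

The nontrivial conjugacy classes are those of $-1$ and of three elements
$g_1,g_2,g_3$ of order $4$. For $-1$, we have $\Lambda_{-1}=\Lambda$ and
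$\Lambda'_{-1}=Q\times\TT$, and $\alpha$ is the multiplication map. Write
$H^*(BQ\times B\TT)=H^*(Q)[u]$, and let $c_1,c_2$ be the Chern classes of
$\Lambda\subset\mathrm{U}(2)$. Then
\begin{equation}\label{chern}
\alpha^*c_1=2u,\qquad\alpha^*c_2=u^2+e .
\end{equation}

For $g_i$, the map $\psi$ identifies $\Lambda'_{g_i}$ with $A_i$. In a suitable
basis, $A_i=\{\mathrm{diag}(z,\pm z)\}$, and the kernel of $\alpha$ is generated by
$\mathrm{diag}(1,-1)$. So the first diagonal entry identifies $\Lambda_{g_i}$ with
$\TT$. Let $\ell$ and $\ell+a$ be the first Chern classes of the two diagonal
entries. Then $H^*(BA_i)=\ZZ_2[\ell,a]/(2a)$, and the image of $\alpha^*$ is
$\ZZ_2[\ell]$. We put
\[
V=\bigoplus_{i=1}^3H^*(BA_i)/\ZZ_2[\ell]\simeq\FF_2^3\otimes a\FF_2[\ell,a],
\qquad c=\ell(\ell+a).
\]
This is also the torsion subgroup of $\prod_iH^*(BA_i)$. Let $I\subset\FF_2^3$ be
the subspace of vectors whose entries sum to zero.

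\begin{lemma}\label{basis}
The group $H^*(B\Lambda)$ is the direct sum of the free $\ZZ_2[c_2]$-module on $1$
and $c_1$ and of a subgroup $T$ killed by $2$. Restriction maps $T$ isomorphically
onto
\[
(I\otimes a\FF_2[c])\oplus(\FF_2^3\otimes a^2\FF_2[a,c])\subset V .
\]
\end{lemma}

\begin{proof}
The Euler class $t$ in \eqref{gysin} is $c_1$, and $c_2$ restricts to $e$ on $Q$.
Every class in $H^2(Q)$ is the restriction of the first Chern class of a character
of $\Lambda/\TT=Q/\{\pm1\}$. By \eqref{gysin}, these Chern classes and $1$ generate
$H^*(B\Lambda)$ as a module over $\ZZ_2[c_1,c_2]$.

By Lemma~\ref{detect}, we may compute in $\prod_iH^*(BA_i)$. There $c_1$ and $c_2$
become $2\ell+a$ and $c$ in each factor. Each nontrivial character of $\Lambda/\TT$
is trivial on exactly one of the $A_i$, so the Chern classes of the characters form
$I\otimes a$.Further, $c_1$ acts on $V$ as multiplication by $a$, and $c_1^2-4c_2$ becomes
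$(1,1,1)\otimes a^2$. Since $I$ and $(1,1,1)$ span $\FF_2^3$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmE}]
The even groups vanish by Proposition~\ref{periodic}. Let $n=2m-1$ with $m\ge1$, and
use the subscript $m$ for the part of degree $2m$. By Proposition~\ref{pgroup}, we
have to compute the finite groups $H_{2m}(E_Q^\circ,BQ)$ and $H_{2m}(E_Q^\circ)$.
They are dual to $H^{2m+1}(E_Q^\circ,BQ)$ and $H^{2m+1}(E_Q^\circ)$.

All the pieces of $E_Q^\circ$ have cohomology in even degrees only. In the
Mayer--Vietoris sequence, we cancel the three summands $H^{2m}(B\Lambda_{g_i})$
against their images. The two cohomology groups are then the cokernels of
\[
(\alpha^*,-\psi^*)\colon H^{2m}(B\Lambda)\to R_m\oplus V_m ,
\]
where $R=H^*(Q)[u]$ in the first case and $R=H^*(Q)[u]/H^*(Q)$ in the second.

Write $m=2s$ or $m=2s+1$, and accordingly put $v=(u^2+e)^s$ or $v=u(u^2+e)^s$. Then
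$R_m=\ZZ_2v\oplus R_m^{\mathrm{tors}}$. By Lemma~\ref{basis}, $T_m$ injects into the
$\FF_2$-vector space $V_m$, which has dimension $3m$. For any complement $V'_m$ of
the image, $R_m\oplus V'_m$ maps isomorphically onto the cokernel of
$T_m\to R_m\oplus V_m$. It remains to divide by the image of the free generator of
$H^{2m}(B\Lambda)$.

\medskip\noindent
\textit{Case 1.} Let $m=2s$. Then $\dim T_m=3s$, so $\dim V'_m=3s$. By
\eqref{chern}, the generator $c_2^s$ maps to the sum of $v$ and a torsion element.
The cokernel is therefore isomorphic to $R_m^{\mathrm{tors}}\oplus(\ZZ/2)^{3s}$.

\medskip\noindent
\textit{Case 2.} Let $m=2s+1$. Then $\dim T_m=3s+2$, so $\dim V'_m=3s+1$. The
generator $c_1c_2^s$ maps to $(2v,\nu)$, where $\nu=(1,1,1)\otimes ac^s$. The
element $\nu$ is not in the image of $T_m$, so we may choose $V'_m$ to contain it.
The relations $2v=\nu$ and $2\nu=0$ show that the cokernel is isomorphic to
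$R_m^{\mathrm{tors}}\oplus\ZZ/4\oplus(\ZZ/2)^{3s}$.

\medskip
For $R=H^*(Q)[u]$, we have $R_m^{\mathrm{tors}}\simeq\bigoplus_{j=1}^mH^{2j}(Q)$.
This is $(\ZZ/8)^s\oplus(\ZZ/2)^{2s}$ in Case~1 and
$(\ZZ/8)^s\oplus(\ZZ/2)^{2s+2}$ in Case~2. Hence $H_{2m}(E_Q^\circ,BQ)\simeq L_n$.

For the other choice of $R$, the group $R_m^{\mathrm{tors}}$ lacks the summand
$H^{2m}(Q)\simeq H_n(Q)$. Hence $H_n(Q)\oplus H_{2m}(E_Q^\circ)\simeq L_n$ as well.
The theorem now follows from Propositions~\ref{finite} and~\ref{pgroup}.
\end{proof}

\end{document}
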